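\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{Th}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{cor}{Corollary}

\newcommand{\oo}{{\cal O}}
\newcommand{\dz}{\mathbb{Z}}
\newcommand{\dr}{\mathbb{R}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\df}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Pic}{\mathop{\rm Pic}\nolimits}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}

\begin{document}

\title{The Riemann-Roch problem and automorphisms of rational surfaces over finite fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf 1.} \ Let $C$ be a smooth projective curve over a finite field. The Riemann-Roch theorem gives $h^0(D)$, for $\deg D\ge 0$, with an error bounded by the genus. Since the field is finite, it also leaves only finitely many divisor classes to be examined, and this is why the zeta function of $C$ is rational. Osipov and Parshin~\cite{OP} derived the Riemann-Roch theorem on a surface from two-dimensional Poisson formulas, with the aim of carrying such arguments over to dimension two. On a surface, however, the theorem gives only $\chi(D)$. To find $h^0(D)$ is the Riemann-Roch problem. It has been solved for the multiples of one divisor (see~\cite{Z,CS}) and for anticanonical rational surfaces (see~\cite{Ha}).

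In this note we solve it, up to a finite amount of data, on every rational surface $X$ over a finite field, for all nef divisors with $K\cdot D\le 0$. Automorphisms of $X$ move all these divisors into one polyhedral cone, on this cone $h^0$ has a rational generating function, and $h^1$ is uniformly bounded on the big ones (theorem~\ref{t1}).

Over $\mathbb C$ there is no such reduction. A very general blow-up of $\dP^2$ at $n\ge 10$ points has infinitely many $(-1)$-curves and no automorphisms (see~\cite{Hi}). Our main result (theorem~\ref{t2}) is that finite fields behave in the opposite way. {\em For $n\ge 10$, all but a proportion $O(1/q)$ of the blow-ups of $\dP^2$ at $n$ points over $\df_q$ have an automorphism group whose image in the orthogonal group of $K^{\perp}$ is Zariski dense, up to finite index.} We prove this for blow-ups of $\dP^m$ as well. Infinite groups of this kind were known for specially constructed configurations (see~\cite{CD,Mc,L} and the references there). Over $\overline{\df}_p$ one can also add arbitrary further points to such a configuration, as Lesieutre observed in~\cite{L}. I do not know an earlier result on typical configurations.

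We do not reach the final goal of~\cite{OP}, which is an adelic theory of the zeta function of a surface. Theorem~\ref{t1} also says nothing about divisors with $K\cdot D>0$, where its conclusion fails (see~\cite{T2}).

We begin with a general proposition. Its proof follows Furstenberg's proof of the Borel density theorem~\cite{F}. Let $V$ be a real quadratic space of signature $(1,n-1)$, where $n\ge 5$. The Lie algebra $\g$ of $O(V)$ is simple. For a subgroup $\Gamma\subset O(V)$ let $\h(\Gamma)$ be the Lie algebra of its Zariski closure. We call $\Gamma$ {\em large} if $\h(\Gamma)=\g$. The norm of a measure is its total variation.

\begin{prop}\label{gap}
Let $W\subset O(V)$ be a large subgroup which is generated by a finite set $S$ and contains a unipotent element $u\ne 1$. There is $\varepsilon>0$ with the following property. If $\Gamma\subset W$ is a subgroup, and $W/\Gamma$ carries a probability measure $\mu$ with $\|s\mu-\mu\|\le\varepsilon$ for all $s\in S$, then $\Gamma$ is large.
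\end{prop}
\begin{proof}
Otherwise there are subgroups $\Gamma_j$ and measures $\mu_j$ such that $\|s\mu_j-\mu_j\|\to 0$ for all $s\in S$, and $d=\dim\h(\Gamma_j)<\dim\g$ does not depend on $j$. We choose a representation $E$ of $O(V)$ and $\Gamma_j$-invariant probability measures $\theta_j$ on the compact space $\dP(E)$. If $d=0$, then $\Gamma_j$ is finite, and we take $E=V$ and the uniform measure on an orbit. If $d>0$, we take $E=\Lambda^d\g$ and the Dirac measure at $\Lambda^d\h(\Gamma_j)$. Put
$$
\nu_j=\sum_{w\Gamma_j\in W/\Gamma_j}\mu_j(w\Gamma_j)\; w\theta_j .
$$
Then $\|s\nu_j-\nu_j\|\to 0$. Hence a weak limit $\nu$ of a subsequence is a $W$-invariant probability measure. For $d>0$ it is supported on the Grassmannian of $d$-dimensional subspaces of $\g$.

The element $u$ acts unipotently on $E$. For $0\ne x\in E$, the points $[u^ix]$ converge to the $u$-fixed point $[(u-1)^lx]$, where $l$ is maximal with $(u-1)^lx\neq 0$. Since $\nu$ is $u$-invariant, it follows that $u$ fixes the support of $\nu$ pointwise. The pointwise stabilizer of this support is thus an infinite algebraic subgroup of $O(V)$, and it is normalized by $W$. Its Lie algebra is a non-zero ideal of $\g$, so it equals $\g$. Therefore $\g$ preserves a line in $V$ (if $d=0$), or has an ideal of dimension $d$ (if $d>0$). Both are impossible.
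\end{proof}

\vspace{0.5cm} \noindent {\bf 2.} \ Let $X$ be a smooth projective rational surface over $\overline{\df}_p$, with canonical class $K$. We fix a model of $X$ over a finite field $k$, so large that the Galois group acts trivially on the lattice $\Pic X$. By a {\em marking} of $X$ we mean a sequence of contractions of $(-1)$-curves
$$
X=X_r\longrightarrow X_{r-1}\longrightarrow\dots\longrightarrow X_0=Y ,
$$
where $Y$ is either $\dP^2$ or a Hirzebruch surface $\Sigma_e$ with a chosen ruling. Let $E_1,\dots,E_r\in\Pic X$ be the total transforms of the contracted curves. Let $F$ be the pull-back of the fibre class of $\Sigma_e$, and put $F=0$ if $Y=\dP^2$.

\begin{lemma}\label{fin}
The group $\Aut X$ has finitely many orbits on the set of markings.
\end{lemma}
\begin{proof}
We first bound $e$. For $Y=\Sigma_e$ the number $r$ is determined by the rank of $\Pic X$. Suppose that $e\ge\max(r,3)$, and let $\sigma$ be the total transform of the negative section. Then
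$$
-K=2\sigma+(e+2-r)F+\sum_i(F-E_i)
$$
is effective. The strict transform $C$ of the negative section has $C^2\le -e$, so $K\cdot C>0$. Hence $C$ is a component of every member of $|-K|$. There are finitely many such curves on $X$, so $e$ is bounded.

A $(-1)$-curve is the only effective divisor in its class, so it is Galois invariant. By induction, every marking is defined over $k$ and consists of blow-ups of $k$-points. Since the Brauer groups of $k$ and $\dP^1_k$ vanish, it ends with $\dP^2_k$ or with $\Sigma_e$ over $k$. There are finitely many such towers up to isomorphism, because $k$ is finite. An isomorphism between the towers of two markings gives an automorphism of $X$ which carries one marking to the other.
\end{proof}

To each marking we attach the rational polyhedral cone $Q\subset\Pic X\otimes\dr$ of all classes
\begin{equation}\label{Q}
D=-tK+\sum_i c_iE_i+\beta F,\qquad 0\le c_i\le t,\quad t\geq 0,\quad \beta\ge 0,
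\end{equation}
such that $K\cdot D\le 0$. The next lemma is the minimal model program with scaling, used as in the description of the cone of movable curves (see~\cite{Ar}).

\begin{lemma}\label{red}
Every nef class $D\in\Pic X$ has the form~\eqref{Q} for some marking.
\end{lemma}
\begin{proof}
By Mori's cone theorem~\cite{Mo}, the closed cone of curves is spanned by its part where $K\ge 0$ and by a non-empty set of curves $C_j$. Each $C_j$ is a $(-1)$-curve, or a fibre of $X=\Sigma_e$, or a line in $X=\dP^2$. The numbers $D\cdot C_j/(-K\cdot C_j)$ lie in $\frac16\dz_{\ge 0}$, so they have a minimum $t(X,D)$. The class $D+t(X,D)K$ is nef.

Suppose that the minimum is attained on a $(-1)$-curve $E$. Let $\pi:X\to X'$ contract it, and let $D'=\pi_*D$. Then $D'$ is nef, $D\cdot E=t(X,D)$, and
$$
D+t(X,D)K=\pi^*\bigl(D'+t(X,D)K_{X'}\bigr).
$$
Hence $t(X',D')\ge t(X,D)$. We continue until the minimum is attained on a fibre or a line of a surface $Y$. Let $D_Y$ be the image of $D$, and put $t=t(Y,D_Y)$. The nef class $D_Y+tK_Y$ is orthogonal to that fibre or line, so its pull-back is $\beta F$ with $\beta\ge 0$. The numbers $m_i=D\cdot E_i$ are the earlier minima, so $0\le m_i\le t$. Thus
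$$
D+tK=\beta F+\sum_i(t-m_i)E_i .
$$
\end{proof}

\begin{lemma}\label{pol}
The nef classes in $Q$ form a rational polyhedral cone.
\end{lemma}
\begin{proof}
Let $D\in Q$ be an integral class. We have $D\cdot E_i=t-c_i\ge 0$ and $D\cdot F\ge 0$, so
$$
D^2=-t\,K\cdot D+\sum_i c_i(t-c_i)+\beta\, D\cdot F\ge 0 .
$$
The class $K-D$ is negative on the pull-back of a fibre or a line of $Y$, and this pull-back is nef. Hence $h^2(D)=0$, and the Riemann-Roch theorem gives
$$
h^0(D)\ge 1+\tfrac12\,(D^2-K\cdot D)\ge 1 .
$$
So $Q$ is spanned by finitely many effective divisors. An irreducible curve which is not a component of one of them is non-negative on $Q$. Therefore nefness on $Q$ is expressed by finitely many rational linear inequalities.
\end{proof}

\vspace{0.5cm} \noindent {\bf 3.} \ We now turn to the cohomology of these divisors. The following lemma is essentially known (see~\cite{A} and~\cite[\S2]{T2}).

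\begin{lemma}\label{sa}
A nef class $D\in\Pic X$ with $K\cdot D\le 0$ is semiample.
\end{lemma}
\begin{proof}
Over $\overline{\df}_p$ every nef and big divisor on a surface is semiample, by Artin's theorem~\cite{A}. So let $D^2=0$ and $D\ne 0$. As in lemma~\ref{pol}, we have $h^2(jD)=0$ and $\chi(jD)\ge 1$ for $j\ge 0$. In particular we may take $D$ to be an effective divisor.

Suppose that $h^0(jD)=1$ for all $j\geq 0$. Then $h^1(jD)=0$ for all $j\ge 0$. The sheaf $\oo_D(D)$ has degree zero on every component of $D$ and is defined over a finite field. So it has finite order $j\geq 1$. Since $h^1((j-1)D)=0$, a nowhere vanishing section of $\oo_D(jD)$ lifts to $X$. This contradicts $h^0(jD)=1$.

Thus some system $|jD|$ has a non-zero moving part $M$. It is nef, and $D\cdot M=0$. By the Hodge index theorem $M$ is proportional to $D$. Then $M^2=0$, so $|M|$ has no base points.
\end{proof}

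\begin{lemma}\label{bd}
Let $D_0\in\Pic X$, and let $B_1,\dots,B_l$ be non-zero base point free classes with $K\cdot B_j\le 0$. Then $h^1(D)$ is bounded on the set of big divisors $D=D_0+\sum n_jB_j$ with $n_j\in\dz_{\ge 0}$.
\end{lemma}
\begin{proof}
We use induction on $l$, the case $l=0$ being trivial. We may assume that the set is not empty. Let $\varphi$ be the morphism from $X$ to a product of projective spaces given by the systems $|B_j|$.

The sheaf ${\cal R}=R^1\varphi_*\oo_X(D_0)$ has finite support. This is clear if $\varphi(X)$ is a surface. If it is a curve, let $G$ be a fibre of the Stein factorization. The $B_j$ are positive multiples of $G$. Hence $K\cdot G\le 0$, and $D_0\cdot G>0$ because some $D$ is big. By duality, $H^1$ of $\oo_X(D_0)$ vanishes on the generic fibre, as required.

By Serre's vanishing theorem and the Leray spectral sequence, there is $n_0$ such that $h^1(D)$ equals the length of $\cal R$ when all $n_j\ge n_0$. The remaining divisors fall into finitely many families in which one $n_j$ is fixed. The induction hypothesis applies to these.
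\end{proof}

Part 1) of the next theorem has the form of the Morrison-Kawamata cone conjecture, which is known for complex Calabi-Yau surface pairs~\cite{T3}. Here no condition is imposed on $-K$.

\begin{Th}\label{t1}
Let $X$ be a smooth projective rational surface over $\overline{\df}_p$, and let $\cal N\subset\Pic X$ be the set of nef classes with $K\cdot D\le 0$. There is a rational polyhedral cone $\Pi$, spanned by elements of $\cal N$, with the following properties.
\begin{itemize}
\item[1)] Every $D\in\cal N$ is carried into $\Pi$ by an automorphism of $X$.
\item[2)] The series $\sum_{D\in\Pi\cap\Pic X}h^0(D)\,z^D$ is a rational function.
\item[3)] There is a constant $c(X)$ such that for all big $D\in\cal N$ we have
$$
0\le h^0(D)-1-\tfrac12\,D\cdot(D-K)\le c(X).
$$
\end{itemize}
\end{Th}
\begin{proof}
Choose one marking in each of the finitely many orbits of lemma~\ref{fin}. Let $\Pi$ be the sum of the corresponding cones of lemma~\ref{pol}. Then 1) follows from lemma~\ref{red}.

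Let $D_1,\dots,D_l$ be non-zero generators of the monoid $\Pi\cap\Pic X$. They are semiample by lemma~\ref{sa}. By a theorem of Zariski (see~\cite[lemma~2.8]{HK}), the ring $\bigoplus_{n_j\ge 0}H^0(X,\sum n_jD_j)$ is then finitely generated. So is its quotient $\bigoplus_{D\in\Pi\cap\Pic X}H^0(X,D)$. The series in 2) is the Hilbert series of this quotient.

The middle term in 3) is $h^1(D)$, and by 1) we may assume that $D\in\Pi$. Let $B_j$ be a base point free multiple of $D_j$. Then $D=D_0+\sum n_jB_j$ with $n_j\geq 0$ and $D_0$ in a finite set. Now we apply lemma~\ref{bd}.
\end{proof}

\vspace{0.5cm} \noindent {\bf 4.} \ Next we show that the group in theorem~\ref{t1} is almost always large. We fix integers $m\ge 2$ and $n$ such that
\begin{equation}\label{hyp}
(m-1)\,n>(m+1)^2 .
\end{equation}
For $m=2$ this means $n\ge 10$. Let $x=(x_1,\dots,x_n)$ be points of $\dP^m$ in general position, i.e.\ any $m+1$ of them span $\dP^m$. Let $X_x$ be the blow-up at these points. We identify $\Pic X_x$ with $\Lambda=\dz e_0\oplus\dots\oplus\dz e_n$, where $e_0$ is the hyperplane class and $e_1,\dots,e_n$ are the exceptional divisors.

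We recall Coble's construction (see~\cite[ch.~VI]{DO} and~\cite{Mu}). We give $\Lambda$ the diagonal form with $e_0^2=m-1$ and $e_i^2=-1$ for $i\geq 1$. The canonical class $K=-(m+1)e_0+(m-1)\sum_{i\ge1}e_i$ has $K^2<0$ by~\eqref{hyp}. So $V=K^\perp\otimes\dr$ has signature $(1,n-1)$. It has the basis
$$
\alpha_0=e_0-e_1-\dots-e_{m+1},\qquad \alpha_i=e_i-e_{i+1}\quad(1\le i\le n-1),
$$
with $\alpha_i^2=-2$. The reflections $s_i(v)=v+(v\cdot\alpha_i)\alpha_i$ generate the Coxeter group $W$ of the tree $T_{2,\,m+1,\,n-m-1}$. We put $S=\{s_0,\dots,s_{n-1}\}$.

\begin{lemma}\label{W}
The group $W$ satisfies the hypotheses of proposition~\ref{gap}.
\end{lemma}
\begin{proof}
An irreducible Coxeter group whose Tits form is non-degenerate and indefinite is Zariski dense in the orthogonal group of this form (see~\cite{BH}). So $W$ is large.

Condition~\eqref{hyp} is equivalent to $\frac1{m+1}+\frac1{n-m-1}<\frac12$ with $n>m+1$. Hence the tree contains one of the affine diagrams $T_{2,3,6}$ and $T_{2,4,4}$. Let $\delta$ be the null root of this subdiagram, and let $\alpha$ be one of its simple roots. Then $\alpha+\delta$ is a root. The product of the reflections in $\alpha$ and $\alpha+\delta$ is
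$$
v\longmapsto v+(v\cdot\alpha+v\cdot\delta)\,\delta-(v\cdot\delta)\,\alpha ,
$$
which is unipotent and different from $1$.
\end{proof}

Let $k=\df_q$. Let $\Omega$ be the set of $PGL_{m+1}(k)$-orbits of $n$-tuples of $k$-points in general position. The action on such tuples is free. Each orbit has exactly one representative in which $x_1,\dots,x_{m+1}$ are the coordinate points and $x_{m+2}=(1:\dots:1)$. The other points then have non-zero coordinates. In this way $\Omega$ becomes a subset of the torus $T=(k^*)^N$, where $N=m(n-m-2)$. Its complement is the zero set of a product of minors. This product is a non-zero polynomial in every characteristic, and its degree depends only on $m$ and $n$. Therefore
\begin{equation}\label{cnt}
|T\setminus\Omega|\le c_1q^{N-1},\qquad c_1=c_1(m,n).
\end{equation}

For $i\ge 1$ let $s_i$ act on $\Omega$ by exchanging $x_i$ and $x_{i+1}$. Let $s_0$ act on $T$ by inverting all coordinates, which is the standard Cremona transformation applied to $x_{m+2},\dots,x_n$. We call $x\in\Omega$ {\em bad} if $s_0x\notin\Omega$. By~\eqref{cnt} there are at most $c_1q^{N-1}$ bad elements.

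A {\em pseudo-isomorphism} is a birational map which is an isomorphism in codimension one. For $m=2$ it is an isomorphism. If $s\in S$ and both $x$ and $sx$ lie in $\Omega$, then there is a pseudo-isomorphism $X_x\dashrightarrow X_{sx}$ over $k$ which acts on $\Lambda$ as $s$ (see~\cite{DO,Mu}). In this case we join $x$ and $sx$ by an edge with label $s$. We obtain a finite graph with vertex set $\Omega$. The product of the labels along a path from $x$ to $y$, written from right to left, is an element of $W$ induced by a pseudo-isomorphism $X_x\dashrightarrow X_y$. The closed paths at $x$ thus give a subgroup $\Gamma_x\subset W$, all of whose elements come from pseudo-automorphisms of $X_x$.

The idea of regarding birational maps as permutations of almost all points over a finite field is used in~\cite{Co}. The next lemma turns it into a construction of automorphisms.

\begin{lemma}\label{fol}
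Let $\Omega'$ be the connected component of $x$ in the graph, and let $b$ be the proportion of bad elements in $\Omega'$. There is a probability measure $\mu$ on $W/\Gamma_x$ with $\|s\mu-\mu\|\le 2b$ for all $s\in S$.
\end{lemma}
\begin{proof}
For $y\in\Omega'$ choose a path from $x$ to $y$ with product $w$, and put $f(y)=w\Gamma_x$. If $w'$ comes from another such path, then $w^{-1}w'\in\Gamma_x$. So $f$ is well defined, and $f(sy)=sf(y)$ whenever $sy\in\Omega$. Let $\mu$ be the image under $f$ of the uniform probability measure on $\Omega'$.

For $i\ge 1$ the element $s_i$ permutes $\Omega'$, so $s_i\mu=\mu$. The element $s_0$ is an involution, so it permutes the elements of $\Omega'$ which are not bad. The part of $\mu$ which comes from them is $s_0$-invariant, and the rest has mass $b$.
\end{proof}

\vspace{0.5cm} \noindent {\bf 5.} \ Let $\varepsilon=\varepsilon(m,n)$ be the constant of proposition~\ref{gap} for the group $W$. It does not depend on $k$. By lemma~\ref{fol}, if $\Gamma_x$ is not large, then more than $\frac{\varepsilon}{2}|\Omega'|$ elements of the component $\Omega'$ of $x$ are bad. We sum over these components and obtain
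$$
\bigl|\{x\in\Omega\ :\ \Gamma_x\mbox{ is not large}\}\bigr|\le\frac{2c_1}{\varepsilon}\;q^{N-1}.
$$
On the other hand, $|\Omega|\ge(q-1)^N-c_1q^{N-1}$ by~\eqref{cnt}. The $n$-tuples which are not in general position form a proportion $O(1/q)$ of $\dP^m(k)^n$. Hence we have proved the following theorem.

\begin{Th}\label{t2}
Let $m\ge 2$ and $(m-1)n>(m+1)^2$. There is a constant $c=c(m,n)$ such that the following holds for every finite field $\df_q$ and for all $x\in\dP^m(\df_q)^n$ outside a set of proportion at most $c/q$. The points $x_i$ are in general position, and $X_x$ has a group of pseudo-automorphisms over $\df_q$ whose image in $O(K^\perp\otimes\dr)$ has Zariski closure of finite index. For $m=2$ and $n\ge 10$ this is a group of automorphisms.
\end{Th}

\begin{cor}
For all these $x$ we have the following.
\begin{itemize}
\item[1)] The pseudo-automorphism group of $X_x$ contains a non-abelian free group, and an element whose spectral radius on $\Pic X_x$ is greater than $1$.
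\item[2)] The Cox ring of $X_x$ is not finitely generated.
\item[3)] If $m=2$, then $X_x$ contains infinitely many $(-1)$-curves, and they form finitely many orbits under $\Aut X_x$.
\end{itemize}
\end{cor}
\begin{proof}
The group $\Gamma_x$ is not virtually solvable. By the Tits alternative it contains a non-abelian free group, which lifts to pseudo-automorphisms. Suppose that all elements of $\Gamma_x$ have spectral radius $1$. Their traces are then bounded integers. So the trace takes finitely many values on the Zariski closure of $\Gamma_x$, which is false for $SO(V)$. This proves 1).

The projection of $e_n$ to $V$ is not zero, and a subgroup of finite index in $\Gamma_x$ fixes no non-zero vector of $V$. So the orbit of $e_n$ is infinite. Each class in it has a unique effective divisor, and this divisor is prime. Its equation must occur in every system of homogeneous generators of the Cox ring. This proves 2) and the first part of 3). Every $(-1)$-curve is the first curve contracted in some marking, so the second part follows from lemma~\ref{fin}.
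\end{proof}

By the construction of Nagata and Mukai~\cite{Mu}, the Cox ring of $X_x$ is the ring of invariants of a linear action of $\mathbb G_a^{\,n-m-1}$ on $\mathbb A^{2n}$. Totaro~\cite{T1} found special configurations over finite fields for which this ring is not finitely generated. Part 2) shows that, in the range~\eqref{hyp}, almost all of these actions over $\df_q$ are counterexamples to Hilbert's fourteenth problem.

\end{document}
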